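# Perturbations of the Kepler Conjecture

Claude

*Autonomous unpublished manuscript*

The Kepler conjecture, now a theorem of Hales and Ferguson, states that a packing of equal balls in $\mathbb R^3$ has density at most $\pi/\sqrt{18}$. The formulation in [FH] attaches a score to each ball and derives the density bound from an upper bound on the score. That bound is proved in [H1], [H2], [H3], and a later variant of the proof has been checked formally [H4].

The theorem concerns one shape and one size. If the balls are altered by an amount $\varepsilon$, it bounds the density only up to an error of order $\varepsilon$. This paper removes the error. Write $\delta_T(K)$ and $\delta_L(K)$ for the greatest densities of translative and of lattice packings of a convex body $K$. We show that there is an absolute constant $\varepsilon>0$ with the following properties.

- If $K\subset\mathbb R^3$ and $K-K$ is within a factor $1+\varepsilon$ of an ellipsoid, then $\delta_T(K)=\delta_L(K)$ (Theorem 4.4).
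- Every packing of balls with radii in $[1,1+\varepsilon]$ has density at most $\pi/\sqrt{18}$ (Theorem 5.2).

Each statement contains the Kepler conjecture. We also prove a stability theorem for equal balls, with the best possible exponent (Theorem 5.4).

One would like to have $\delta_T=\delta_L$ for all convex bodies. This holds in the plane [R]. Whether it fails in some dimension is Problem 1 of [Z], and the survey [BK] records that no example was known. We show that **it fails in every dimension $d\ge4$** (Theorem 6.6). In dimension nine it fails arbitrarily close to the ball (Proposition 6.7).

In $\mathbb R^3$, the equality was known for space-tiling polytopes, cylinders, bodies lying between a ball and its circumscribed rhombic dodecahedron, and bodies whose difference bodies are of these kinds [BK, §4]. Theorem 4.4 appears to be the first result that covers an open set of bodies. The planar analogue of Theorem 5.2 is due to Blind [B] and G. Fejes Tóth. General upper bounds in space, not known to be sharp, are given in [DGOV] and [LOV]. Stability in dimensions 8 and 24 is treated in [BRR].

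Several ideas are borrowed. Comparing a simplex of a packing with the lattice it generates comes from the planar theory. Kallus [K] expands the lattice density near the ball. Flatley and Theil [FT] separate defects from a complex of tetrahedra and octahedra. The monotonicity of solid angles in Lemma 5.1 goes back, for tetrahedra, to Cooper and Rivin [CR].

The constant $\varepsilon$ comes from a compactness argument, and we have no numerical value for it. We do not decide whether $\delta_T=\delta_L$ for all bodies in $\mathbb R^3$, the only remaining dimension. Sections 2–5 use the computer-assisted theorem of Hales and Ferguson, including its equality case. Theorem 6.6 uses no computer calculation.

## 1. Tetrahedra and Octahedra

We identify a packing of unit balls with its set $\Lambda$ of centers, called *vertices*. Two vertices are *neighbors* if their distance is at most $2.51$.

A *pattern* is an orthogonal image of the twelve vectors from a vertex to its neighbors in the face-centered cubic or the hexagonal close packing. The faces of its convex hull are eight equilateral triangles and six squares, all of side $2$. Two points of a pattern are at distance $2$ if they span an edge, at distance $\sqrt8$ if they span a diagonal of a square, and at distance more than $3$ otherwise.

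Suppose $v$ has exactly twelve neighbors. Its *deviation* $\operatorname{dev}(v)$ is the least $t\le1$ such that the vectors to them can be matched with a pattern, with errors at most $t$. If there is no such $t$, or if $v$ does not have twelve neighbors, set $\operatorname{dev}(v)=1$.

In Sections 1–5, $\eta$ and $\varepsilon$ are small positive parameters. The letters $c,C$ denote positive absolute constants, and $o(1)$ denotes a quantity that is uniformly small when $\eta$ and $\varepsilon$ are small.

A *cell* is the convex hull of four or six vertices that can be matched, within $1/100$, to the vertices of a regular tetrahedron or octahedron of edge $2$. We write $P^\circ$ for the regular model of a cell $P$, and $v\in P$ when $v$ is one of its vertices.

**Lemma 1.1.** *Suppose that $v$ and its neighbors have deviation at most $\eta$. Then $v$ belongs to exactly eight tetrahedral and six octahedral cells, one for each face of its pattern. Each is within $C\eta$ of a regular cell, and their tangent cones at $v$ tile space. Every point that is at least as close to $v$ as to all its neighbors lies within $1.5$ of $v$.*

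*Proof.* Two neighbors of $v$ are neighbors of each other exactly when they correspond to an edge of the pattern. So the triangles give tetrahedral cells.

Let $v_1,\dots,v_4$ correspond to a square, in cyclic order. Then $v_2,v_4$ correspond to a diagonal of a square in the pattern of $v_1$. The other two corners of that square are the only neighbors of $v_1$ adjacent to both $v_2$ and $v_4$. One is $v$, and the other is a vertex $v'=v_2+v_4-v+O(\eta)$. The vertices $v,v_1,\dots,v_4,v'$ span an octahedral cell.

Conversely, the neighbors of $v$ in any cell correspond to a face of the pattern. They determine the cell, because distinct vertices are at least $2$ apart. The remaining assertions hold for an exact pattern, with $\sqrt2$ in place of $1.5$, and persist under small perturbations. ∎

**Lemma 1.2.** *Let $P$ be a cell within $C\eta$ of a regular one. Every point of $P$ is within $1.5$ of a vertex of $P$, and is farther than $1.6$ from every other vertex. Within distance $1.6$ of any of its vertices, $P$ agrees with its tangent cone.*

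*Proof.* A regular cell has circumradius at most $\sqrt2$. The planes of the faces missing a given vertex are at distance $\sqrt{8/3}>1.6$ from it. This gives the first and last assertions. Any other vertex $w$ therefore lies outside $P$. For a point $y=\sum\mu_iv_i$ of a face,
$$|w-y|^2=\sum\mu_i|w-v_i|^2-\sum_{i<j}\mu_i\mu_j|v_i-v_j|^2\ge4-\tfrac13(2+C\eta)^2>1.6^2 .\qquad∎$$

We need coordinates on cells. Let $u$ run over the six vectors $\sqrt2(e_i\pm e_j)$, $i<j$. They generate the face-centered cubic lattice, of determinant $\sqrt{32}$. After a rotation, a tetrahedral cell has edge vectors $Au$, with $A$ near $I$.

After a rigid motion, an octahedral cell has vertices $c_i\pm\sqrt2Ae_i$, with $A$ near $I$ and $c_i$ near $0$. For $u=\sqrt2(e_i\pm e_j)$, set $d_u=c_i-c_j$. The twelve edge vectors are then $Au\pm d_u$, up to sign. The volumes of the two kinds of cell are
$$\tfrac16\sqrt{32}\det A\quad\text{and}\quad\tfrac23\sqrt{32}\det A. \tag{1.3}$$

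The map $S\mapsto(\langle Su,u\rangle)_u$ is an isomorphism from symmetric matrices to $\mathbb R^6$. With $|d|=\max|d_u|$, we have
$$\sum_u\langle Su,u\rangle=8\operatorname{tr}S,\qquad |d|\le C\max_u|\langle d_u,u\rangle|. \tag{1.4}$$
For the inequality, note that the right side controls coordinates $i$ and $j$ of $c_i-c_j$. Coordinate $k$ is then controlled through $c_i-c_j=(c_i-c_k)+(c_k-c_j)$.

**Lemma 1.5.** *Near a regular cell, the edge lengths are smooth coordinates on the space of congruence classes of cells.*

*Proof.* The first variations of the lengths are $\frac12\langle\dot Au\pm\dot d_u,u\rangle$, with $d=0$ for a tetrahedron. If they vanish, then $\dot d=0$ and $\dot A$ is skew. The number of edges equals the dimension of the space of congruence classes, so the inverse function theorem applies. ∎

## 2. Scoring

Let $\Lambda$ be saturated, with Voronoi cells $\Omega(v)$. For a polyhedron $Y$, set
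$$\Gamma(Y)=-\delta_{oct}\operatorname{vol}Y+\tfrac13\sum_{v\in\Lambda}\operatorname{sol}(Y,v),$$
where $\operatorname{sol}$ is the solid angle. This function is additive. The constants $\delta_{oct}$ and $pt$ are determined by $\Gamma(P^\circ)=0$ for the octahedron and $\Gamma(P^\circ)=pt$ for the tetrahedron.

In [FH], each vertex $v$ receives a *decomposition star* and a *score* $\sigma(v)$, which depend only on the packing within a bounded distance of $v$. We use the following features of the construction [FH, §§1–3, especially (3.9)–(3.12) and Lemma 3.13].

1. The *$Q$-system* is a family of nonoverlapping simplices. It consists of all *quasi-regular* tetrahedra, which are spanned by four mutual neighbors, and of certain *quarters*. A quarter has five edges of length at most $2.51$ and one of length between $2.51$ and $\sqrt8$. If an octahedron is a union of four quarters around a diagonal, then the quarters around one such diagonal are in the system.
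2. The rest of space is divided into *$V$-cells*. They agree with Voronoi cells, except near a negatively oriented face of a simplex of the system that is not shared with another such simplex. A face is *negatively oriented* if its plane separates the circumcenter from the opposite vertex.
3. Arcs joining mutually adjacent neighbors of $v$ cut the unit sphere at $v$ into *standard regions*, and $\sigma(v)$ is the sum of their scores. A region scores $4\Gamma(Y)$ for the part $Y$ of the $V$-cell over it, plus the scores at $v$ of the simplices of the system at $v$ over it.
4. A quasi-regular tetrahedron of circumradius less than $1.41$ scores $\Gamma$ at each vertex. The four scores of a quarter add up to $4\Gamma$.
5. A quasi-regular tetrahedron scores at most $pt$, and a quadrilateral region scores at most $0$.

Define the *excess* of $v$ by $E(v)=(8\,pt-\sigma(v))/(4\delta_{oct})$.

**Theorem 2.1** (Hales and Ferguson; see [H1, §1] and [H2, §1]).

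(a) *Decomposition stars, regarded as finite marked clusters of vertices, lie in a compact space on which the score is continuous.*

(b) *On this space $E\ge0$. Equality implies that the vertices within $2.51$ of the center, other than the center, form a pattern.*

(c) *For every saturated packing, the sum of $\sqrt{32}+E(v)-\operatorname{vol}\Omega(v)$ over the vertices in a ball of radius $r\ge1$ is bounded above by a constant times $r^2$.*

**Lemma 2.2.** *There is $\gamma=\gamma(\eta)\in(0,1]$ such that $E(v)\ge\gamma$ whenever $\operatorname{dev}(v)>\eta$.*

*Proof.* Otherwise, a sequence of stars with deviation greater than $\eta$ converges to a star with $E=0$. Twelve neighbors then converge to a pattern. A thirteenth neighbor would give a thirteenth vertex within $2.51$ of the center in the limit. So the deviations tend to $0$, a contradiction. ∎

Fix an absolute constant $R_0$ exceeding by at least $10$ the range of dependence of the score. Call $v$ *deep* if all vertices within $R_0$ of it have deviation at most $\eta$. For $v\in P$, set
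$$\omega(P,v)=\operatorname{sol}(P,v)-\operatorname{sol}(P^\circ),$$
where $\operatorname{sol}(P^\circ)$ is the solid angle at a vertex of $P^\circ$. At a deep vertex, Lemma 1.1 gives $\sum_{P\ni v}\omega(P,v)=0$.

**Lemma 2.3.** *At each deep vertex there is a decomposition $E(v)=\sum_{P\ni v}E(P,v)$ with $E(P,v)\ge0$. If all the vertices of $P$ are deep, then*
$$\sum_{v\in P}E(P,v)=\operatorname{vol}P-\operatorname{vol}P^\circ-\frac1{3\delta_{oct}}\sum_{v\in P}\omega(P,v).$$

*Proof.* Near a deep vertex, the quasi-regular tetrahedra are the tetrahedral cells. The long edge of a quarter joins two neighbors of a common vertex. By the proof of Lemma 1.1, the quarter is therefore one of four pieces of an octahedral cell. So the $Q$-system consists locally of the tetrahedral cells, together with some octahedral cells cut into four.

The circumcenter of each of these simplices is within $C\eta$ of the center of its cell. A negatively oriented face must therefore contain the diagonal of an octahedron, and is shared by two quarters. Thus the $V$-cells agree with the Voronoi cells outside the $Q$-system.

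By Lemmas 1.1 and 1.2, the standard regions at $v$ correspond to the cells $P\ni v$. The part of $\Omega(v)$ over such a region is $\Omega(v)\cap P$, and the sets $\Omega(w)\cap P$, for $w\in P$, partition $P$.

Let $\sigma(P,v)$ be the score of the region. Properties 3 and 4 give $\sum_{v\in P}\sigma(P,v)=4\Gamma(P)$, whether $P$ is a tetrahedron, a quartered octahedron, or an undivided octahedron. Set
$$E(P,v)=\frac{\Gamma(P^\circ)-\sigma(P,v)}{4\delta_{oct}}.$$
This is nonnegative by Property 5. Its sum over $P\ni v$ is $E(v)$, and its sum over $v\in P$ is $(\Gamma(P^\circ)-\Gamma(P))/\delta_{oct}$. ∎

## 3. Defects

Density always means upper density. To bound it, it suffices to treat periodic packings. Indeed, the bodies contained in a cube of side $\ell$ can be repeated periodically, and those meeting the boundary of the cube cover a fraction $O(1/\ell)$ of it.

Let $X$ be a periodic packing of unit balls, and let $V$ be the volume of a period. From now on, sums and counts are taken over one period. Suppose we are given periodic numbers $m(v)$ for $v\in X$, and *gaps* $g_{vw}$ for pairs of neighbors, such that
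$$|m(v)-\sqrt{32}|\le20\varepsilon,\qquad 0\le g_{vw}\le|v-w|-2\le2(\varepsilon+g_{vw}). \tag{3.1}$$
The goal is to prove $\sum m(v)\le V$.

Extend $X$ to a saturated periodic packing $\Lambda$, and make the choices in its $Q$-system periodically. Set $m=0$ at the added vertices. A *defect* is an added vertex or a vertex of deviation greater than $\eta$. Let $N$ be the number of defects, and let $t(v)\in[0,\infty]$ be the distance from $v$ to the nearest one.

We use the score near the defects and the cells away from them. A slowly growing weight joins the two. For $\kappa,\theta\in(0,1)$, set
$$\varphi(v)=\begin{cases}0,&t(v)\le R_0,\\ \min\{1,\theta\exp(\kappa t(v))\},&t(v)>R_0,\end{cases}\qquad \varphi_P=\min_{v\in P}\varphi(v).$$
At most $MN$ vertices have $\varphi<1$, where $M$ depends only on $\kappa$ and $\theta$.

We consider only cells having a vertex with $\varphi>0$. All their vertices lie in $X$. Let $g(P)$ be the sum of the gaps along the edges of $P$, and set
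$$G=\sum_P\varphi_Pg(P),\qquad \Xi=\kappa G+\theta N+\varepsilon MN.$$
By Lemma 1.5 and (3.1), $|\omega(P,v)|\le C(\varepsilon+g(P))$.

**Lemma 3.2.** *If $a(P,v)$ is periodic and $|a(P,v)|\le C(\varepsilon+g(P))$, then*
$$\sum_v\varphi(v)\sum_{P\ni v}a(P,v)=\sum_P\varphi_P\sum_{v\in P}a(P,v)+O(\Xi).$$

*Proof.* The difference is the sum of the terms $(\varphi(v)-\varphi_P)a(P,v)$. Cells have diameter less than $3$.

There are at most $CN$ cells with $\varphi_P=0$. On them $\varphi\le C\theta$, so they contribute $O(\theta N)$. There are at most $CMN$ cells with $0<\varphi_P<1$. On them $\varphi(v)-\varphi_P\le C\kappa\varphi_P$, so they contribute $O(\kappa G+\varepsilon MN)$. The other cells contribute nothing. ∎

Set $\lambda_P=1/24$ for a tetrahedron and $\lambda_P=1/9$ for an octahedron. Then $\sum_{P\ni v}\lambda_P=1$ at a deep vertex, and $\sum_{v\in P}\lambda_P\sqrt{32}=\operatorname{vol}P^\circ$. The *surplus* of a cell is
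$$F(P)=\operatorname{vol}P-\lambda_P\sum_{v\in P}m(v).$$

**Proposition 3.3.** $\displaystyle V-\sum_{v\in X}m(v)\ \ge\ \sum_P\varphi_PF(P)+\gamma N-C\,\Xi.$

*Proof.* By Theorem 2.1(c) and periodicity, the left side is at least
$$\sum_{v\in\Lambda}\bigl(E(v)+\sqrt{32}-m(v)\bigr).$$
Split each term with the weights $1-\varphi(v)$ and $\varphi(v)$.

Every term is at least $-20\varepsilon$. At a defect, $\varphi=0$ and the term is at least $\gamma-20\varepsilon$, by Lemma 2.2 or because $m=0$. So the first part is at least $\gamma N-20\varepsilon MN$.

For the second part, $E(P,v)\ge0$ gives $\sum\varphi(v)E(v)\ge\sum_P\varphi_P\sum_{v\in P}E(P,v)$. Apply Lemma 2.3, and then Lemma 3.2 with $a=\omega$, for which the left side vanishes. This gives
$$\sum_v\varphi(v)E(v)\ge\sum_P\varphi_P(\operatorname{vol}P-\operatorname{vol}P^\circ)-C\,\Xi .$$
Lemma 3.2 with $a(P,v)=\lambda_P(m(v)-\sqrt{32})$ gives
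$$\sum_v\varphi(v)\bigl(m(v)-\sqrt{32}\bigr)=\sum_P\varphi_P\Bigl(\lambda_P\sum_{v\in P}m(v)-\operatorname{vol}P^\circ\Bigr)+O(\Xi).$$
Subtracting completes the proof. ∎

**Corollary 3.4.** *Suppose that a class of packings satisfies $\sum_P\varphi_PF(P)\ge cG-C\,\Xi$ for all small $\eta,\varepsilon$, with absolute constants $c,C$. Then the parameters can be fixed so that, throughout the class,*
$$V-\sum_{v\in X}m(v)\ge c'(G+N)$$
*with an absolute constant $c'>0$.*

*Proof.* Fix $\eta$, and hence $\gamma$. Choose $\kappa$ with $C\kappa\le c/2$, and then $\theta$ with $C\theta\le\gamma/4$. This fixes $M$. Finally take $\varepsilon$ with $C\varepsilon M\le\gamma/4$. ∎

## 4. Translates

Let $B$ be the unit ball, and suppose $B\subset\frac12(K-K)\subset(1+\varepsilon)B$. Let $\|\cdot\|$ be the norm with unit ball $\frac12(K-K)$. Translates $K+v$ and $K+w$ have disjoint interiors exactly when $\|v-w\|\ge2$.

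Let $\Delta$ be the infimum of the determinants of lattices whose nonzero vectors have norm at least $2$. Then $\delta_L(K)=\operatorname{vol}K/\Delta$. The value for the ball gives $\sqrt{32}\le\Delta\le(1+\varepsilon)^3\sqrt{32}$.

For the set $X$ of translation vectors of a periodic packing of $K$, take
$$m(v)=\Delta,\qquad g_{vw}=\|v-w\|-2.$$
These satisfy (3.1). The hypothesis on the norm is invariant under rotations, so we may use the coordinates of Section 1 on each cell. No smoothness is assumed.

**Lemma 4.1.** *If $|u|=2$ and $x,y=u+o(1)$, then $\|x\|-\|y\|=\frac12\langle x-y,u\rangle+o(1)|x-y|$.*

*Proof.* A subgradient $p_x$ of the norm at $x$ satisfies $|p_x|\le1$ and $\langle p_x,x\rangle=\|x\|\ge|x|/(1+\varepsilon)$. Hence $p_x=u/2+o(1)$, and likewise for $p_y$. By convexity, $\|x\|-\|y\|$ lies between $\langle p_y,x-y\rangle$ and $\langle p_x,x-y\rangle$. ∎

**Lemma 4.2.** *Let $A=I+o(1)$, and set $s_u=\|Au\|-2$. Then*
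$$\sqrt{32}\det A\ge\Delta+\sqrt2\sum_us_u-o(1)\sum_u|s_u|.$$

*Proof.* For symmetric $S$, set $\Phi(S)=(\|(A+S)u\|-2)_u$ and $\Psi(S)=(\frac12\langle Su,u\rangle)_u$. Then $\Psi$ is invertible and $\Phi(0)=s=o(1)$. By Lemma 4.1, $\Phi-\Psi$ has Lipschitz constant $o(1)$ on the ball $|S|\le2|\Psi^{-1}s|$.

The map $S\mapsto S-\Psi^{-1}\Phi(S)$ is therefore a contraction of that ball. Its fixed point satisfies $\Phi(S)=0$ and $\Psi(S)=-s+o(1)|s|$. By (1.4), $\operatorname{tr}S=-\frac14\sum s_u+o(1)|s|$.

The nonzero vectors of the face-centered cubic lattice, other than the vectors $\pm u$, have length at least $\sqrt8$. So all nonzero vectors of its image under $A+S$ have norm at least $2$. Thus $\sqrt{32}\det(A+S)\ge\Delta$. Finally, $\det A=\det(A+S)-\operatorname{tr}S+o(1)|S|$. ∎

**Lemma 4.3.** *Every cell under consideration satisfies $F(P)\ge g(P)/5$.*

*Proof.* For a tetrahedron, the numbers $s_u$ are the gaps. Formula (1.3) and Lemma 4.2 give $F(P)\ge(\sqrt2/6-o(1))g(P)$.

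For an octahedron, Lemma 4.1 gives the gaps as
$$g_u^\pm=\|Au\pm d_u\|-2=s_u\pm\tfrac12\langle d_u,u\rangle+o(1)|d|.$$
Subtracting the two formulas and using (1.4) gives $|d|\le Cg(P)$. Adding them gives $s_u=\frac12(g_u^++g_u^-)+o(1)g(P)$. Formula (1.3) and Lemma 4.2 now give $F(P)\ge(\sqrt2/3-o(1))g(P)$. ∎

**Theorem 4.4.** *There is $\varepsilon>0$ with the following property. Let $K\subset\mathbb R^3$ be a convex body such that $\mathcal E\subset K-K\subset(1+\varepsilon)\mathcal E$ for some ellipsoid $\mathcal E$ centered at the origin. Then $\delta_T(K)=\delta_L(K)$.*

*Proof.* Both densities are affine invariants, so we may assume $\mathcal E=2B$. Lemma 4.3 and Corollary 3.4 give $\Delta|X|\le V$ for every periodic packing. Its density $|X|\operatorname{vol}K/V$ is thus at most $\delta_L(K)$. ∎

## 5. Unequal Balls

Now let $X$ be the set of centers of a periodic packing of balls with radii $r_v\in[1,1+\varepsilon]$. Take
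$$m(v)=\sqrt{32}\,r_v^3,\qquad g_{vw}=|v-w|-r_v-r_w.$$
Again (3.1) holds. Let $q(P)$ be the sum of $(r_v-r_w)^2$ over the edges of $P$.

Here a cell can have negative surplus, of order $q(P)$. We control the total loss by using the fact that the solid angles at a vertex add up to $4\pi$.

**Lemma 5.1.** *Every cell under consideration satisfies*
$$F(P)\ge cg(P)-Cq(P),\qquad \sum_{v\in P}(r_v-1)\,\omega(P,v)\le-cq(P)+C\varepsilon g(P).$$

*Proof.* By Lemma 1.5, there is a nearly regular polyhedron $P'$ of the same type as $P$, with edge lengths $r_v+r_w$. At a regular cell, the partial derivatives of the volume with respect to the edge lengths are equal by symmetry. They are positive by homogeneity. Hence
$$\operatorname{vol}P\ge\operatorname{vol}P'+cg(P),\qquad \omega(P,v)=\omega(P',v)+O(g(P)).$$

Let $r=(r_v)_{v\in P}$, let $\bar r$ be its mean, and write $r=\bar r\mathbf 1+\rho$. Then $|\rho|^2$ is comparable to $q(P)$.

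The smooth function $\operatorname{vol}P'-\lambda_P\sqrt{32}\sum r_v^3$ of $r$ vanishes on the diagonal. It is invariant under the symmetry group of $P^\circ$, which is transitive on vertices. Its gradient on the diagonal is therefore parallel to the diagonal, and so is zero. Thus the function is $O(q(P))$. This proves the first inequality.

The vector $(\omega(P',v))_v$ is homogeneous of degree zero in $r$ and vanishes on the diagonal. So it equals $J\rho/\bar r+O(q(P))$, where $J$ is its derivative at $\mathbf 1$. The matrix $J$ annihilates the constants and commutes with the symmetry group.

For a tetrahedron, the vectors of sum zero form one absolutely irreducible representation. For an octahedron they form two inequivalent ones, consisting of the vectors that are odd or even under the antipodal map. So $J$ is a scalar on each of these spaces.

Each scalar is negative. To see this, increase the radius at one vertex $v$. In the octahedron, also change the radius at the opposite vertex at the same or the opposite rate. The remaining triangle or square stays fixed, and $v$ moves away from it along the axis. So the solid angle at $v$ has negative derivative. In each of the three cases, the variation of $r$ is a constant plus a vector in the relevant summand with positive entry at $v$.

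It follows that $\langle\mathbf 1,J\rho\rangle=0$ and $\langle\rho,J\rho\rangle\le-cq(P)$. Since $0\le r_v-1\le\varepsilon$, the sum in the lemma is
$$\langle\rho,J\rho\rangle/\bar r+O(\varepsilon q(P)+\varepsilon g(P)).$$
This proves the second inequality. ∎

**Theorem 5.2.** *There is $\varepsilon>0$ such that every packing of balls in $\mathbb R^3$ with radii in $[1,1+\varepsilon]$ has density at most $\pi/\sqrt{18}$. If a periodic packing attains this bound, then its balls are congruent and each touches twelve others.*

*Proof.* Apply Lemma 3.2 with $a(P,v)=(r_v-1)\omega(P,v)$. The left side vanishes, so Lemma 5.1 gives
$$\sum_P\varphi_Pq(P)\le C(\varepsilon G+\Xi).$$
By the first inequality of that lemma, $\sum\varphi_PF(P)\ge cG-C\,\Xi$ for small $\varepsilon$. Corollary 3.4 gives
$$V-\sqrt{32}\sum_{v\in X}r_v^3\ge c'(G+N). \tag{5.3}$$
The density is thus at most $(4\pi/3)/\sqrt{32}=\pi/\sqrt{18}$.

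In the case of equality, $G=N=0$. Then $\varphi\equiv1$ and $\Xi=0$, so $g$ and $q$ vanish on every cell. Thus neighbors touch and have equal radii. By the last assertion of Lemma 1.1, any vertex $w\ne v$ is strictly closer to some neighbor of $v$ than to $v$. So the graph of neighbors is connected, and all radii agree. ∎

**Theorem 5.4.** *If $k$ unit balls are packed in a cube of side $\ell$, then*
$$\sum_v\operatorname{dev}(v)\le C\bigl(\ell^3-\sqrt{32}\,k+\ell^2\bigr).$$

*Proof.* Repeat the cube periodically, and apply (5.3) with all radii equal to $1$. At most $C(N+\ell^2)$ vertices have $t(v)\le R_0+3$ or lie within $3$ of the boundary of the cube. Each contributes at most $1$ to the sum.

At any other vertex $v$, all fourteen cells have $\varphi_P\ge\theta$. By Lemma 1.5, each is within $Cg(P)$ of a regular cell. These cells are connected through common faces, and a regular cell of given type is determined by one face and a side of that face. Placing the cells one after another gives $\operatorname{dev}(v)\le C\sum_{P\ni v}g(P)$. These vertices contribute at most $CG/\theta$, and $\theta$ has been fixed as an absolute constant. ∎

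Thus the mean deviation is bounded by a constant times the loss in density. Dilating the face-centered cubic packing by $1+t$ makes both quantities of order $t$. So $\operatorname{dev}$ cannot be replaced by a smaller power of itself.

## 6. Higher Dimensions

Fix $n\ge3$. We construct a polytope in $\mathbb R^n\times\mathbb R$ with $\delta_T>\delta_L$. Constants may now depend on $n$. A lattice is *admissible* for a symmetric body $D$ if it has no nonzero point in the interior of $D$, that is, if it packs $D/2$.

Let $L\subset\mathbb Z^n$ be the lattice of vectors whose coordinates all have the same parity. Its Voronoi cell is
$$W=\Bigl\{x:|x_j|\le1,\ \sum|x_j|\le n/2\Bigr\},\qquad \operatorname{vol}W=2^{n-1}.$$
The *facet vectors* are the *even* vectors $\pm2e_j$ and the *odd* vectors $(\pm1,\dots,\pm1)$. Since $n\ge3$, each facet vector $\alpha$ lies in the relative interior of the facet $\langle\alpha,x\rangle=|\alpha|^2$ of $2W$.

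We attach a nonnegative convex function $f_\alpha$ to each facet vector. For even $\alpha$, set $f_\alpha(z)=2|z|$. For odd $\alpha$ with $\alpha_1=1$, let $z_\alpha\in(-\frac12,\frac12]$ be congruent to $(\sum\alpha_j-1)/4$ modulo $1$, and set
$$f_\alpha(z)=\max\{0,\ 8|z-z_\alpha|-2\},\qquad f_{-\alpha}(z)=f_\alpha(-z).$$
For small $\varepsilon\ge0$, let $D_\varepsilon$ be the centrally symmetric polytope defined by
$$|z|\le1,\qquad \langle\alpha,x\rangle\le|\alpha|^2(1-\varepsilon f_\alpha(z))\ \text{ for all }\alpha,\qquad |x_i|+|x_j|\le4(1-\varepsilon)\ \text{ for }i\ne j.$$
Then $D_0=2Z$, where $Z$ is the prism $W\times[-\frac12,\frac12]$.

**Lemma 6.1.** *For small $\varepsilon>0$, there is a periodic packing of $D_\varepsilon/2$ with one translate per volume $(1-\varepsilon)^n\operatorname{vol}W$.*

*Proof.* Consider the lattice $Y_0$ and its coset $Y_1$ given by
$$Y_0=\Bigl\{\bigl((1-\varepsilon)\beta,\ \tfrac14\textstyle\sum\beta_j+k\bigr):\beta\in(2\mathbb Z)^n,\ k\in\mathbb Z\Bigr\},$$
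$$Y_1=\Bigl\{\bigl((1-\varepsilon)\beta-n\varepsilon e_1,\ \tfrac14(1+\textstyle\sum\beta_j)+k\bigr):\beta\in(2\mathbb Z+1)^n,\ k\in\mathbb Z\Bigr\}.$$
Their union has the stated density. By symmetry, it suffices to check that no nonzero point $(x,z)$ of $Y_0\cup Y_1$ is interior to $D_\varepsilon$. This is clear if some $|\beta_j|\ge3$. The other cases are as follows.

- If $\beta=0$, then $|z|\ge1$.
- If $\beta=\pm2e_j$, then $f_\beta(z)\ge1$ and $\langle\beta,x\rangle=4(1-\varepsilon)$.
- If $\beta$ has two coordinates equal to $\pm2$, then the corresponding sum $|x_i|+|x_j|$ equals $4(1-\varepsilon)$.
- If $\beta$ is an odd facet vector with $\beta_1=1$, then $z\equiv z_\beta+\frac12\pmod1$. So $f_\beta(z)\ge2$, while $\langle\beta,x\rangle=n(1-2\varepsilon)$.
- If $\beta$ is an odd facet vector with $\beta_1=-1$, then $\langle\beta,x\rangle=n$. ∎

**Lemma 6.2.** *A lattice that tiles space by $Z$ has one of two forms.*

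(Layers) *It is generated by $L\times\{0\}$ and a vector $(t,1)$.*

(Columns) *It is generated by $(0,1)$ and the vectors $(\beta,s(\beta))$, $\beta\in L$, where $s$ is linear.*

*Proof.* We first show that the centers of any tiling of $\mathbb R^n$ by translates of $W$ form a coset of $L$. Adjacent facet vectors are either two orthogonal even vectors, an even and an odd vector with inner product $2$, or two odd vectors with inner product $n-2$. So all dihedral angles lie in $[\pi/2,\pi)$, and those along an odd facet exceed $\pi/2$.

Let $H$ be an odd facet of a tile. It overlaps a facet $H'$ of another tile, and $H'$ is a translate of $H$. If $H'\neq H$, then a ridge of $H'$ crosses the relative interior of $H$. At a generic point of the crossing, the half-space beyond $H$ is filled by wedges. One has angle in $(\pi/2,\pi)$, and the others have angles at least $\pi/2$. Such angles cannot add up to $\pi$. Hence $H'=H$, and the set of centers is invariant under the odd vectors. These generate $L$, which proves the claim.

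Now take a lattice tiling by $Z$. Each generic horizontal section is a tiling by $W$, and so determines a coset of $L$. If the heights of the lattice points form the group $\mathbb Z$, we obtain layers. Otherwise every height is interior to the height interval of some tile. The coset is then locally constant, and hence equals $L$. The tiles over each point of $L$ form a complete column, which gives the second form. ∎

**Lemma 6.3.** *For small $\varepsilon>0$, every admissible lattice for $D_\varepsilon$ has determinant greater than $(1-\varepsilon)^n\operatorname{vol}W$.*

*Proof.* Suppose that a sequence $\varepsilon\to0$ has admissible lattices $L_\varepsilon$ with
$$\det L_\varepsilon\le(1-\varepsilon)^n\operatorname{vol}W.$$
Asymptotic notation now refers to this sequence. By Mahler's selection theorem [GL], we may assume that $L_\varepsilon$ converges. The limit is admissible for $2Z$ and has determinant at most $\operatorname{vol}Z$. So it tiles by $Z$.

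If $(x,z)\in L_\varepsilon$, $|z|<1$, and $x$ tends to a facet vector $\alpha$, then all the defining inequalities of $D_\varepsilon$ but one are strict. Admissibility forces
$$\langle\alpha,x\rangle\ge|\alpha|^2(1-\varepsilon f_\alpha(z)). \tag{6.4}$$

**Case 1. The limit consists of layers.** Integrate the inequality $1\ge k-\binom k2$ over a period, where $k$ is the number of translates of $Z$ covering a point. This gives
$$\det L_\varepsilon\ge\operatorname{vol}W-\frac12\sum_{0\ne(x,z)\in L_\varepsilon}(1-|z|)_+\operatorname{vol}\bigl(W\cap(W+x)\bigr).$$
Only boundedly many terms are nonzero. When $|z|<1$, admissibility places $W\cap(W+x)$ in a slab of width $O(\varepsilon)$. So terms with $|z|\to1$ are $o(\varepsilon)$.

For the other terms, $(x,z)\to(\beta,0)$ with $0\ne\beta\in L$, and the intersection lies in a shrinking neighborhood of $W\cap(W+\beta)$. If $\beta$ is not a facet vector, this set has dimension at most $n-2$, and the term is $o(\varepsilon)$. If $\beta$ is a facet vector $\alpha$, then (6.4) bounds the term by $\varepsilon|\alpha|f_\alpha(0)$ times the area of the facet of $W$, plus $o(\varepsilon)$.

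Let $w_\alpha$ be the fraction of the volume of $W$ in the cone over that facet. We obtain
$$\det L_\varepsilon\ge\Bigl(1-n\varepsilon\sum_\alpha w_\alpha f_\alpha(0)-o(\varepsilon)\Bigr)\operatorname{vol}W.$$
For even $\alpha$, we have $f_\alpha(0)=0$ and $w_\alpha>0$. The odd vectors have equal weights. The mean of $f_\alpha(0)$ over them is $0$ if $n$ is even, since then $z_\alpha=\pm\frac14$. It is $1$ if $n$ is odd, since then $z_\alpha$ takes the values $0$ and $\frac12$ equally often. Thus $\sum w_\alpha f_\alpha(0)<1$, a contradiction.

**Case 2. The limit consists of columns.** Then $L_\varepsilon$ contains a generator $(a\tau,a)\to(0,1)$. Admissibility gives $b:=a-1\ge0$. The points of $L_\varepsilon$ can be written as
$$(A\beta+z\tau,\ z),\qquad \beta\in L,\quad z\in s_\varepsilon(\beta)+a\mathbb Z,$$
where $A\to I$, $\tau\to0$, and $s_\varepsilon\to s$ are linear data. Its determinant is $a\det A\operatorname{vol}W$.

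Let $S$ be the symmetric part of $A-I$. Set $y_\alpha=\langle S\alpha,\alpha\rangle/|\alpha|^2$ and $\tau_\alpha=\langle\tau,\alpha\rangle/|\alpha|^2$. The numbers $y_\alpha$ determine $S$. Their mean over the even vectors and their mean over the odd vectors both equal $(\operatorname{tr}S)/n$. Inequality (6.4) becomes
$$y_\alpha+z\tau_\alpha\ge-\varepsilon f_\alpha(z)\qquad\text{for }z\in s_\varepsilon(\alpha)+a\mathbb Z,\ |z|<1. \tag{6.5}$$

Take the representative $z\in[0,a)$. If both $z$ and $z-a$ lie in $(-1,1)$, eliminating $\tau_\alpha$ gives
$$y_\alpha\ge-\varepsilon\bigl[(1-z/a)f_\alpha(z)+(z/a)f_\alpha(z-a)\bigr].$$
Otherwise one of them, say $z'$, has $|z'|\le b$, and then $y_\alpha\ge-\varepsilon f_\alpha(z')-o(b)$.

In either case $y_\alpha\ge-C\varepsilon-o(b)$. The two formulas for the trace then give
$$\operatorname{tr}S\ge-C\varepsilon-o(b),\qquad |S|\le C(|\operatorname{tr}S|+\varepsilon)+o(b).$$
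Adding a skew matrix to a positive definite matrix does not decrease its determinant, so $\det A\ge\det(I+S)$. The assumed bound on $\det L_\varepsilon$ therefore gives
$$b+\operatorname{tr}S\le-n\varepsilon+o(b+|\operatorname{tr}S|+\varepsilon).$$
It follows that $b=O(\varepsilon)$, that $S=O(\varepsilon)$, and that $\operatorname{tr}S\le-n\varepsilon+o(\varepsilon)$.

Let $\xi_j$ be the fractional part of $s(2e_j)$. The lower bounds above give
$$y_{2e_j}\ge-4\xi_j(1-\xi_j)\varepsilon-o(\varepsilon).$$
Since $\sum_jy_{2e_j}=\operatorname{tr}S$, we must have $\xi_j=\frac12$ and $y_{2e_j}=-\varepsilon+o(\varepsilon)$ for every $j$. Applying (6.5) at the two values $z=\pm\frac12+o(1)$ now gives $\tau=o(\varepsilon)$.

For odd $\alpha$ with $\alpha_1=1$, the equalities $\xi_j=\frac12$ give $s(\alpha)\equiv\frac14\sum\alpha_j\pmod{\frac12}$. So $s(\alpha)$ is congruent modulo $1$ to one of the numbers $z_\alpha\pm\frac14$. Both lie in $(-1,1)$, and $f_\alpha$ vanishes at both. By (6.5), $y_{-\alpha}=y_\alpha\ge-o(\varepsilon)$. Averaging over the odd vectors gives $\operatorname{tr}S\ge-o(\varepsilon)$, a contradiction. ∎

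**Theorem 6.6.** *For every $d\ge4$, there is a centrally symmetric convex polytope $K\subset\mathbb R^d$ with $\delta_T(K)>\delta_L(K)$.*

*Proof.* Take $n=d-1$ and $K=D_\varepsilon/2$ with $\varepsilon>0$ small. A densest lattice packing exists by Mahler's theorem. Lemmas 6.1 and 6.3 show that it is beaten by a packing with two translates per period. ∎

Finally, we show that Theorem 4.4 itself does not extend to all dimensions. We use the computer-assisted result of Dutour Sikirić and van Woerden [DW] that the Hermite constant in dimension nine is $2$. The nonlattice packing below is taken from Conway and Sloane [CS].

**Proposition 6.7.** *Let $\sqrt2<t\le3/2$, and set*
$$D=\{x\in\mathbb R^9:|x|\le t,\ |x_i|+|x_j|\le2\text{ for }i\ne j\}.$$
*Then $\delta_T(D)>\delta_L(D)$. These bodies converge to a ball as $t\to\sqrt2$.*

*Proof.* Let $\mathsf D_9$ be the lattice of integer vectors with even sum. Its *roots* $\pm e_i\pm e_j$ lie on $\partial D$. Every other vector of length at most $\sqrt2$ is interior to $D$.

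The set $\mathsf D_9\cup(\mathsf D_9+(\frac12,\dots,\frac12))$ has one point per unit volume. Its nonzero differences are roots or have length at least $3/2$. So it packs $D/2$. It suffices to rule out an admissible lattice $L'$ of determinant at most $1$.

By [DW], such a lattice has determinant $1$ and attains the Hermite constant. It is therefore perfect [GL]: the matrices $xx^T$, for its minimal vectors $x$, span the $45$-dimensional space of symmetric matrices. These minimal vectors are roots.

Thus each of the $36$ pairs $i<j$ supports a root in $L'$, and some pair supports both $e_i+e_j$ and $e_i-e_j$. Then $2e_i\in L'$. It follows that $e_k\pm e_i\in L'$ for all $k\neq i$, and so $\mathsf D_9\subset L'$, with index $2$.

Choose $x\in L'\setminus\mathsf D_9$. Since $2x\in\mathsf D_9$, the vector $x$ has an even number $k\le8$ of nonintegral coordinates. If $k=0$, then $e_1\in L'$. Otherwise $x$ is congruent modulo $\mathsf D_9$ to a vector with $k$ coordinates $\pm\frac12$ and the rest zero. In either case $L'$ contains a nonzero vector of length at most $\sqrt2$ that is not a root. This contradicts admissibility. ∎
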